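\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\D}{\Delta}
\newcommand{\g}{\gamma}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title[Puiseux series in two variables]{Rationally connected varieties over Puiseux series in two variables}
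\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every rationally connected variety over the field $\bigcup_q \K((x^{1/q},y^{1/q}))$ of Puiseux series in two variables, where $\K$ is algebraically closed of characteristic zero, has a rational point. In particular this field is $C_1$.

From this we deduce the analogue, for two-dimensional local rings, of E.~Artin's conjecture on the maximal abelian extension of $\Q$. The maximal abelian extension of $\K((x,y))$ is $C_1$, and so is that of the fraction field of any excellent Henselian local domain of dimension two with residue field $\K$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $\K$ of characteristic zero and put
\[
R_q=\K[[x^{1/q},y^{1/q}]],\qquad K_q=\Frac R_q,\qquad K_\infty=\bigcup_{q\ge 1}K_q .
\]
We write $R=R_1$ and $K=K_1=\K((x,y))$, and we call $K_\infty$ the field of \emph{Puiseux series in two variables}. By a \emph{rationally connected variety} we mean a smooth projective variety that is geometrically integral and geometrically rationally connected. A field is \emph{$C_1$} if every form of degree $d\ge1$ in more than $d$ variables over it has a nontrivial zero.

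Our main result is this.

\begin{theorem}\label{main}
Every rationally connected variety over $K_\infty$ has a rational point.
\end{theorem}

In other words, a family of rationally connected varieties over a formal neighbourhood of the origin of the plane acquires a rational section after a substitution $(x,y)\mapsto (x^q,y^q)$. Nothing is assumed about the curve over which the family degenerates. Finite covers behave differently. The theorem of Jung and Abhyankar \cite{J}, \cite{Ab} splits them by such a substitution when they are unramified outside $xy=0$, and $\sqrt{x+y}$ shows that some hypothesis is needed. Thus $K_\infty$ is not algebraically closed. Theorem \ref{main} gives the next best property.

\begin{theorem}\label{C1}
The field $K_\infty$ is $C_1$.
\end{theorem}

E.~Artin conjectured that the maximal abelian extension of $\Q$ is $C_1$, see \cite{La}. The fraction fields of two-dimensional strictly Henselian rings resemble totally imaginary number fields in many ways \cite{COP}, \cite{CGP}. We prove that Artin's conjecture holds for them in residue characteristic zero.

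\begin{theorem}[Local analogue of Artin's conjecture]\label{artin}
Let $A$ be an excellent Henselian local domain of dimension two, with algebraically closed residue field of characteristic zero, and let $x,y$ be a system of parameters of $A$. Let $L$ be an algebraic extension of $\Frac A$ containing the roots of all orders of $x$ and $y$, for instance the maximal abelian extension. Then every rationally connected variety over $L$ has a rational point, and $L$ is $C_1$.
\end{theorem}

Colliot-Th\'el\`ene, Ojanguren and Parimala \cite{COP} proved that the maximal abelian extension of $\Frac A$ has cohomological dimension at most one. By theorems of Steinberg and Springer this gives rational points on homogeneous spaces of connected linear groups, quadrics for example, see \cite[Ch.~III]{Se}. Harbater \cite{Ha} then proved the analogue of Shafarevich's conjecture: the absolute Galois group of $K^{ab}$ is free. But a field of cohomological dimension one need not be $C_1$ \cite{Ax}, and it may carry a cubic surface without rational points \cite{CM}. As far as we know, the $C_1$ property of $K^{ab}$ had remained open. For recent work on homogeneous spaces over finite extensions of $K$ see \cite{GL}, and for $C_i$ properties of valued fields see \cite{GK}.

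The proof starts from the theorem of Graber, Harris and Starr \cite{GHS}, applied to an algebraic approximation of the given variety. This produces an approximate point. The difficulty is that its height is not controlled, so that Newton's method does not apply to it. In Section \ref{approximate} we show that an approximate point can nevertheless be corrected, as soon as its precision exceeds a bound that depends only on the variety. The corrections are allowed to have simple poles, and each pole is absorbed by a rational curve. Adding rational curves in order to kill an $H^1$ is an idea of Koll\'ar, Miyaoka and Mori \cite{KMM}, developed in \cite{GHS} and \cite{HT}. It is also close to the use of sprays in Oka theory \cite{Gr}, and to the gluing arguments of \cite{BW}. The patching is of the kind used in \cite{HH}. What is specific to our argument is that all the estimates are uniform in the approximate point.

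These uniform estimates are established in Section \ref{prelim}. In Section \ref{mainproof} we construct approximate points over two discs, join them along an irrational slope, and obtain Theorem \ref{main}. Theorems \ref{C1} and \ref{artin} are deduced in Section \ref{applications}.

\begin{rmk}
Theorem \ref{main} is false in three variables. Consider the conic
\[
U_0^2=(x_1+x_2)U_1^2+(x_1+x_3)U_2^2 .
\]
After the substitution $x_i=s_i^q$, its residue along a linear factor of $s_1^q+s_2^q$ is the class of $s_1^q+s_3^q$, which is not a square in $\K((s_1,s_3))$.
\end{rmk}

\noindent\textbf{Notation.}
The maximal ideal of $R$ is $\m$. The valuation of a vector is the minimum of the valuations of its coordinates. A vector is \emph{unimodular} if its coordinates generate the unit ideal. The valuation ring of a valued field $\Omega$ is $\OO_\Omega$.

\section{Preliminary results}\label{prelim}

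We use three standard facts about rationally connected varieties in characteristic zero.
\begin{itemize}
\item[(RC1)] Over an algebraically closed field, any two points of a rationally connected variety $X$ of positive dimension, distinct or not, are the images of $0$ and $\infty$ under a morphism $f:\PP^1\to X$ that is \emph{very free}, that is, such that $f^*T_X$ is ample \cite[IV.3.9]{Ko}.
\item[(RC2)] In a smooth projective family over a Noetherian base, the set of points with rationally connected fibre is open \cite[IV.3.11]{Ko}.
\item[(RC3)] A rationally connected variety over the function field of a curve over an algebraically closed field has a rational point \cite{GHS}, \cite{dJS}.
\end{itemize}

A variety over $K_\infty$ is defined over some $K_q$. After renaming the variables, it is therefore enough to prove Theorem \ref{main} for a rationally connected variety $X\subset\PP^n_K$ of positive dimension. We fix such an $X$ until the end of Section \ref{mainproof}.

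Choose forms $F=(F_1,\dots,F_s)$ in $R[U_0,\dots,U_n]$, all of the same degree $e\ge 1$, that define $X$ as a scheme. Let $J$ be their Jacobian matrix with respect to $U$. By (RC2) there is a nonzero $\D\in\m$ such that the scheme $\XX$ defined by $F$ in $\PP^n_{R[1/\D]}$ is smooth over $R[1/\D]$, with rationally connected fibres. Let $C$ be the affine cone over $\XX$ with its vertex removed, and $TC$ its relative tangent bundle. We also need two affine $R$-schemes:
\[
Z=\Bigl\{(U,V):\ F(U)=0,\ \sum U_iV_i=1\Bigr\},
\]
\[
T=\bigl\{(U,V,\Xi):\ (U,V)\in Z,\ J(U)\,\Xi=0\bigr\}.
\]
Over $R[1/\D]$, the scheme $Z$ is an affine bundle over $C$, and $T$ is the pull-back of $TC$ to $Z$.

We call an $R$-algebra \emph{admissible} if it is $\D$-adically complete and has no $\D$-torsion. The first lemma is a form of Elkik's lemma \cite{El}.

\begin{lemma}\label{elkik}
Let $A$ be a Noetherian $R$-algebra and $I\subset A[t_1,\dots,t_l]$ an ideal such that $A[t]/I$ becomes smooth over $A$ after inverting $\D$. There is an integer $c\ge 0$ with the following property. If $B$ is an admissible $A$-algebra, $m>c$, and $w\in B^l$ satisfies $I(w)\subset\D^mB$, then there is $w'\in B^l$ with $I(w')=0$ and $w'\equiv w \bmod \D^{m-c}$.
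\end{lemma}

\begin{proof}
Let $G_1,\dots,G_r$ generate $I$. By smoothness, $A[t]/I^2\to A[t]/I$ has a section after inverting $\D$. So there are $\theta_1,\dots,\theta_l\in I[1/\D]$ with $G_i(t+\theta)\in I^2[1/\D]$ for all $i$. Choose $c$ such that the $\D^c\theta_j$ come from $I$ and the $\D^cG_i(t+\theta)$ come from $I^2$. Then $\theta(w)\equiv 0\bmod \D^{m-c}$ and
\[
I(w+\theta(w))\subset\D^{2m-c}B\subset \D^{m+1}B .
\]
The iterates of $w\mapsto w+\theta(w)$ converge to the required $w'$.
\end{proof}

Applied to $Z$, the lemma gives the following statement.
\begin{itemize}
\item[(H)] If $B$ is admissible, $u\in B^{n+1}$ is unimodular and $F(u)\equiv0 \bmod \D^m$ with $m>c$, then $F$ has a unimodular zero $b\equiv u\bmod\D^{m-c}$.
\end{itemize}

By a \emph{valued field over $R$} we mean a valued field $\Omega$ with a homomorphism $R\to\OO_\Omega$ that does not kill $\D$.

\begin{lemma}\label{bounded}
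Let $A$ be an $R$-algebra of finite type, and let $A'$ be a smooth $A[1/\D]$-algebra such that $\Spec A'\to\Spec A[1/\D]$ is surjective. Let $t_1,\dots,t_l$ generate $A'$ over $A[1/\D]$. There is an integer $c$ such that, for every algebraically closed valued field $\Omega$ over $R$, every $R$-homomorphism $A\to\OO_\Omega$ extends to a homomorphism $A'\to\Omega$ that sends each $\D^ct_i$ into $\OO_\Omega$.
\end{lemma}

\begin{proof}
Otherwise choose a counterexample $A\to\OO_{\Omega_c}$ for each $c$, and let $\Omega$ be a nonprincipal ultraproduct of the $\Omega_c$. The ring $\OO_\Omega[1/\D]$ is a valuation ring of an algebraically closed field, so it is strictly Henselian. Hence $A[1/\D]\to\OO_\Omega[1/\D]$ extends to $A'$. The images of the $t_i$ lie in $\D^{-c_0}\OO_\Omega$ for some integer $c_0$. Since $A'$ is defined by finitely many equations, \L o\'s's theorem gives an extension with the same bound $c_0$ for infinitely many $\Omega_c$. This is a contradiction.
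\end{proof}

For $d\ge1$, let $M_d$ be the $R[1/\D]$-scheme of vectors of binary forms
\[
\g(\lambda,\mu)=\sum_{j=0}^d\g_j\lambda^j\mu^{d-j},\qquad \g_j\in\A^{n+1},
\]
that satisfy $F(\g)=0$, have no zero on $\PP^1$, and define a very free curve in a fibre of $\XX$.

\begin{lemma}\label{curves}
The morphisms
\[
M_d\to C\times C,\ \ \g\mapsto(\g_0,\g_d),\qquad\text{and}\qquad M_d\to TC,\ \ \g\mapsto(\g_0,\g_1),
\]
are smooth, the product being taken over $R[1/\D]$. As $d$ varies, the images of the first cover $C\times C$, and the images of the second cover the zero section of $TC$.
\end{lemma}

\begin{proof}
The nonzero solutions of $F=0$ in the vector bundle $\OO(d)^{n+1}$ form a smooth scheme over $\PP^1$, and $\g$ is a section of it. The two morphisms are the restrictions of this section to $\{\lambda\mu=0\}$ and to $\{\lambda^2=0\}$. By the deformation theory of sections, see \cite[II.1]{Ko}, they are smooth at a geometric point $\g$ provided $H^1(\PP^1,\mathcal N(-2))=0$, where $\mathcal N=\ker J(\g)\subset\OO(d)^{n+1}$.

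Let $f$ be the curve defined by $\g$. There is an exact sequence
\[
0\to\OO\xrightarrow{\ \g\ }\mathcal N\to f^*T_{\XX/R}\to0 .
\]
The partial derivatives of $\g$ are killed by $J(\g)$, and $d\cdot\g=\lambda\partial_\lambda\g+\mu\partial_\mu\g$. So the first map factors through $\OO(1)^2$, and it induces zero on $H^1$ after twisting by $\OO(-2)$. Since $f$ is very free, $H^1(f^*T_{\XX/R}(-2))=0$. This proves smoothness.

Given a geometric point $(b,b')$ of $C\times C$, lift a curve given by (RC1) to a vector $\g$. After rescaling $\lambda$ and $\mu$ we have $\g_0=b$ and $\g_d=b'$. The vector $\g(\lambda^2,\mu^2)$ then belongs to $M_{2d}$ and maps to $(b,0)\in TC$.
\end{proof}

The next two propositions say that the curves of Lemma \ref{curves} can be chosen with uniformly bounded denominators.

\begin{prop}\label{join}
There is an integer $c$ with the following property. Let $\Omega$ be an algebraically closed valued field over $R$, and let $b,b'\in\OO_\Omega^{n+1}$ be unimodular zeros of $F$. Then there are integers $l\ge d\ge1$ and vectors $\g,g,g'$ of binary forms, of degrees $d$, $l-d$, $l-d$, with coefficients in $\D^{-c}\OO_\Omega$, such that
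\[
F(\g)=0,\qquad \g_0=b,\qquad\g_d=b',\qquad g\cdot\g=\lambda^l,\qquad g'\cdot\g=\mu^l .
\]
\end{prop}

\begin{proof}
Pull the schemes $M_d$ back to $(Z\times_RZ)[1/\D]$. Smooth morphisms are open, so the images of finitely many affine open subsets of these pull-backs cover the base. On each of them the universal $\g$ has no zero on $\PP^1$. Hence vectors $g,g'$ as above exist with coefficients in its coordinate ring. Apply Lemma \ref{bounded} to the disjoint union of these affine schemes, including the coefficients of $\g,g,g'$ among the generators.
\end{proof}

\begin{prop}\label{teeth}
There are an affine $T$-scheme $W$ of finite type, integers $c$ and $d\ge 2$, and vectors $\Gamma_2,\dots,\Gamma_d\in\OO(W)^{n+1}$ such that:
\begin{enumerate}
\item $W\to T$ becomes smooth after inverting $\D$;
\item the polynomial
\[
\Gamma(\lambda)=U+\Xi\,\lambda+\D^{-c}\bigl(\Gamma_2\lambda^2+\dots+\Gamma_d\lambda^d\bigr)
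\]
satisfies $F(\Gamma(\lambda))=0$ in $\OO(W)[1/\D][\lambda]$;
\item for every algebraically closed valued field $\Omega$ over $R$, every point of $T(\OO_\Omega)$ with $\Xi=0$ lifts to $W(\OO_\Omega)$.
\end{enumerate}
\end{prop}

\begin{proof}
Pull the morphisms $M_d\to TC$ back to $T[1/\D]$. Choose finitely many affine open subsets whose images cover the zero section, and let $W'$ be their disjoint union. Let $\Gamma(\lambda)=\g(\lambda,1)$ be the universal curve on $W'$, and let $d\ge2$ bound its degree. Choose generators $t_i$ of $\OO(W')$ over $\OO(T)[1/\D]$ that include the coefficients of $\Gamma$. Let $c$ be given by Lemma \ref{bounded} for $A=\OO(Z)$ and $A'=\OO(W')/(\Xi)$. We take for $W$ the spectrum of the subring of $\OO(W')$ generated by the image of $\OO(T)$ and by the $\D^ct_i$.
\end{proof}

We now fix $W$. The statements above remain true when $c$ is increased, if we multiply the $\Gamma_j$ by a power of $\D$. So we may fix one integer $c\ge1$ that works in Propositions \ref{join} and \ref{teeth}, and in Lemma \ref{elkik} for each of the four morphisms
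\[
Z\to\Spec R,\qquad W\to\Spec R,\qquad T\to Z,\qquad W\to T .
\]

\section{Approximate zeros}\label{approximate}

Let $\VV$ be the set of real valuations of $K_\infty$ that are nonnegative on $R$ and positive on $\m$.

\begin{definition}
Let $N\ge1$ and $v\in\VV$. A nonzero vector $u\in K_\infty^{n+1}$ is an \emph{$N$-approximate zero at $v$} if
\[
v(F(u))\ge e\,v(u)+N\,v(\D).
\]
\end{definition}

This condition depends only on the point $[u]$ of $\PP^n$. If it holds for $u$, then it holds for every $u'$ such that
\begin{equation}\label{close}
v(u'-u)\ge v(u)+N\,v(\D).
\end{equation}

\begin{theorem}\label{correct}
Put $N=5c+2$. Let $L\subset K_\infty$ be a finite extension of $K$, and suppose that $u\in L^{n+1}$ is an $N$-approximate zero at every $v\in\VV$. Then $X$ has a point over $L(x^{1/q})$ for some $q\ge1$.
\end{theorem}

\begin{proof}
Let $R_L$ be the integral closure of $R$ in $L$. It is a complete normal local domain of dimension two with residue field $\K$. We may assume $u\in R_L^{n+1}$.

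\medskip
\textbf{Step 1.} (A model.)
Let $Y\to\Spec R_L$ be the normalized blow-up of the product of the ideal $(u_0,\dots,u_n)$ and the maximal ideal. Its reduced closed fibre $E$ is a projective curve over $\K$ that contains all the closed points of $Y$. The $u_i$ generate an invertible sheaf $\LL$ on $Y$. A normal Noetherian local domain is the intersection of the discrete valuation rings of its fraction field that dominate it. So the hypothesis on $u$ gives
\begin{equation}\label{approx}
F(u)\in\D^NH^0(Y,\LL^{\otimes e})^s .
\end{equation}
Let $D\subset Y$ be the zero set of $\D$. It is the union of $E$ and of finitely many branches, each finite over $R_L$ and meeting $E$ in one point.

Below, vectors on $Y$ are sections of $\LL^{\oplus (n+1)}$. We apply the results of Section \ref{prelim} to them after choosing a trivialization of $\LL$. Since $F$ is homogeneous, the equations that we write do not depend on this choice.

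\medskip
\textbf{Step 2.} (Rational curves at the general points of $E$.)
Let $\eta$ be a generic point of $E$, and trivialize $\LL$ near $\eta$. By \eqref{approx} and (H), there is a point of $Z(\wh\OO_{Y,\eta})$ with $U\equiv u\bmod\D^{N-c}$. By Proposition \ref{teeth}(3) it lifts to a point of $W$ with $\Xi=0$, with values in the valuation ring of a finite extension of $\Frac\wh\OO_{Y,\eta}$.

The residue characteristic is zero and $x$ vanishes at $\eta$. So this extension becomes unramified after adjoining $x^{1/q}$, for $q$ sufficiently divisible. Choose $q$ that works for all $\eta$. Replace $L$ by $L(x^{1/q})$, and $Y$ by its normalization in this field. The generic points of the new $E$ lie over those of the old one, and \eqref{approx} still holds. Thus we may assume that, for each $\eta$, the point of $W$ is defined over a finite unramified extension of $\wh\OO_{Y,\eta}$. We are going to prove that $X(L)\ne\emptyset$.

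Reduce this point modulo $\D^{N-c}$. It spreads out to a morphism to $W$ from a finite \'etale cover of a neighbourhood of $\eta$ in the subscheme $\{\D^{N-c}=0\}$ of $Y$. At a closed point $P$ of this neighbourhood, the cover has a section over $\wh\OO_{Y,P}/(\D^{N-c})$. Now apply Lemma \ref{elkik} to $W\to\Spec R$. We find that all but finitely many closed points $P\in E$ are \emph{good}, in the following sense:
\begin{itemize}
\item $Y$ and $E$ are regular at $P$, and $D=E$ near $P$;
\item there is $w_P\in W(\wh\OO_{Y,P})$ with $U(w_P)\equiv u$ and $\Xi(w_P)\equiv0\bmod\D^{N-2c}$.
\end{itemize}

At a good point choose $z_P\in\OO_{Y,P}$ that restricts to a local parameter on $E$. Then $\wh\OO_{Y,P}=\K[[t,z_P]]$, where $t$ is an equation of $E$, and $\D$ is a unit times a positive power of $t$. The closure $H_P$ in $Y$ of the divisor $\{z_P=0\}$ of $\Spec\OO_{Y,P}$ is integral and finite over the Henselian ring $R_L$, hence local. So $H_P$ is a Cartier divisor on $Y$ that meets $D$ only at $P$.

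\medskip
\textbf{Step 3.} (Choice of the poles.)
Put $\kappa=c+1$, and consider the coherent sheaf
\[
\EE=\ker\Bigl(J(u):\ (\LL/\D^\kappa\LL)^{\oplus(n+1)}\longrightarrow(\LL^{\otimes e}/\D^\kappa\LL^{\otimes e})^{\oplus s}\Bigr).
\]
It is supported on $D$. We choose a finite set $\Sigma$ of good points, meeting every component of $E$, such that for $H=\sum_{P\in\Sigma}H_P$ and $D^\circ=D\setminus\Sigma$:
\begin{enumerate}
\item[(a)] some section of $\LL$ on $Y$ vanishes nowhere on $D^\circ$;
\item[(b)] $H^1(Y,\EE(H))=0$.
\end{enumerate}
For (a), take a general $\K$-linear combination of the $u_i$. Its zeros on $D$ are good points, and we put them in $\Sigma$. For (b), filter $\EE$ by sheaves that are torsion-free of rank one on integral closed subschemes of $D$. Such a subscheme is either affine or a component of $E$. In the second case $H^1$ vanishes after twisting by any line bundle of large enough degree. So (b) holds as soon as $\Sigma$ has enough points on each component of $E$.

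The irreducible components of $D^\circ$ are affine, so $D^\circ$ is affine with respect to each structure sheaf $\OO_Y/\D^m$. Hence the ring
\[
B=\varprojlim_m H^0(D^\circ,\OO_Y/\D^m)
\]
is admissible, and $B/\D^mB=H^0(D^\circ,\OO_Y/\D^m)$. For $P\in\Sigma$, let $\Lambda_P=\K((z_P))[[t]]$ be the $\D$-adic completion of $\wh\OO_{Y,P}[1/z_P]$. Both $B$ and $\wh\OO_{Y,P}$ map to $\Lambda_P$.

If $\GG$ is a coherent subsheaf of a locally free $\OO_Y/\D^m$-module, then $\GG_P$ has no $z_P$-torsion. So taking polar parts gives an exact sequence
\begin{equation}\label{cousin}
0\to H^0(Y,\GG)\to H^0(D^\circ,\GG)\to\bigoplus_{P\in\Sigma}\wh\GG_P[1/z_P]\big/\wh\GG_P\to H^1(Y,\GG).
\end{equation}

\medskip
\textbf{Step 4.} (Successive approximations.)
Put $\nu=2c+1$. To a point $w\in W(\wh\OO_{Y,P})$ we associate the vector
\begin{equation}\label{beta}
\beta(w)=\Gamma\Bigl(\frac{\D^\nu}{z_P}\Bigr)(w)=U(w)+\frac{\D^\nu\,\Xi(w)}{z_P}+\sum_{j=2}^d\frac{\D^{j\nu-c}\,\Gamma_j(w)}{z_P^j}.
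\end{equation}
It is a zero of $F$, and its coordinates lie in $z_P^{-d}\wh\OO_{Y,P}$.

For every $m\ge 3c+2$ we construct a zero $b\in B^{n+1}$ of $F$ and points $w_P\in W(\wh\OO_{Y,P})$, for $P\in\Sigma$, such that
\begin{equation}\label{ind}
b\equiv u,\quad U(w_P)\equiv u \pmod{\D^\kappa},\qquad b\equiv\beta(w_P)\pmod{\D^m\Lambda_P}.
\end{equation}
For $m=3c+2$ we take the points $w_P$ of Step 2, and a zero $b\equiv u\bmod\D^{N-c}$ given by (H). Then \eqref{ind} holds because $N-2c=2\nu-c=3c+2$.

Suppose that \eqref{ind} holds for $m$, and write $b=\beta(w_P)+\D^m\zeta_P$. Both $b$ and $\beta(w_P)$ are zeros of $F$, and both are congruent to $u$ modulo $\D^\kappa$. As $m\ge\kappa$, Taylor's formula gives $J(u)\zeta_P\equiv0\bmod\D^\kappa$. So $\zeta_P$ defines an element of $\wh\EE_P[1/z_P]$. By (b) and \eqref{cousin} for $\GG=\EE(H)$, there are $\xi\in H^0(D^\circ,\EE)$ and $\xi_P\in\wh\EE_P$ such that
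\begin{equation}\label{split}
\zeta_P+\xi\equiv\xi_P/z_P\pmod{\D^\kappa}\qquad\text{for all }P\in\Sigma .
\end{equation}
Lift $\xi$ to $B^{n+1}$, and $\xi_P$ to $\wh\OO_{Y,P}^{\,n+1}$.

We first correct $b$. We have $F(b+\D^m\xi)\equiv0\bmod\D^{m+\kappa}$. By (H) there is a zero $b'$ of $F$ with
\begin{equation}\label{newb}
b'\equiv b+\D^m\xi\pmod{\D^{m+1}} .
\end{equation}

Next we correct $w_P$. Let $(U,V,\Xi)$ be its image in $T$. We have
\[
J(U)(\Xi+\D^{m-\nu}\xi_P)\equiv0\pmod{\D^{m-\nu+\kappa}} .
\]
Lemma \ref{elkik} for $T\to Z$ gives a point $(U,V,\Xi')$ of $T$ with
\[
\Xi'\equiv\Xi+\D^{m-\nu}\xi_P\pmod{\D^{m-\nu+1}} .
\]
This point is congruent to $(U,V,\Xi)$ modulo $\D^{m-\nu}$, and $m-\nu>c$. So Lemma \ref{elkik} for $W\to T$ lifts it to a point $w'_P\equiv w_P\bmod\D^{m-\nu-c}$. For $j\ge2$, the $j$-th term of \eqref{beta} therefore changes by a multiple of $\D^{2\nu-c}\D^{m-\nu-c}=\D^{m+1}$. Thus
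\begin{equation}\label{neww}
\beta(w'_P)\equiv\beta(w_P)+\D^m\xi_P/z_P\pmod{\D^{m+1}} .
\end{equation}
By \eqref{split}, \eqref{newb} and \eqref{neww}, $b'$ and the $w'_P$ satisfy \eqref{ind} for $m+1$.

\medskip
\textbf{Step 5.} (Algebraization.)
The sequences of Step 4 converge $\D$-adically. Their limits are a unimodular zero $b\in B^{n+1}$ of $F$ and points $w_P$ such that $b=\beta(w_P)$ in $\Lambda_P^{n+1}$. In particular the image of $b$ in $\Lambda_P^{n+1}$ has coordinates in $z_P^{-d}\wh\OO_{Y,P}$. By \eqref{cousin}, the coordinates of $b$ modulo $\D^m$ are global sections of $\LL(dH)/\D^m\LL(dH)$, for every $m$. Since $R_L$ is $\D$-adically complete, the theorem on formal functions shows that $b$ comes from a vector of sections of $\LL(dH)$ on $Y$. This vector is not zero. Its image under $F$ vanishes to every order at a generic point of $E$, so it vanishes identically. We have found a point of $X(L)$.
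\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

By Theorem \ref{correct} it remains to construct, for a given $N\ge 1$, a vector that is an $N$-approximate zero at every $v\in\VV$. We call $\rho(v)=v(y)/v(x)$ the \emph{slope} of $v$.

We begin by making the equations algebraic without changing $\D$. For a polynomial in one variable, a similar approximation that keeps control of the discriminant is used in \cite[Section 4]{PR}. Put $A=\K[[x]][\tau]$, and let $B$ be one of the following rings:
\begin{enumerate}
\item[(i)] $B=\K[\tau][[x]]$, which is an $R$-algebra by $y=x\tau$;
\item[(ii)] $B=R$ with $\tau=y$, under the assumption that $x$ does not divide $\D$.
\end{enumerate}
The second case is needed only in Section \ref{cyclic}.

\begin{lemma}\label{algebraic}
There are forms $F'\in B[U]^s$ of degree $e$, with $F'\equiv F\bmod\D^N$, that have a nontrivial common zero in $B[x^{1/q}]^{n+1}$ for some $q$.
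\end{lemma}

\begin{proof}
By Weierstrass preparation, $\D$ is a unit of $B$ times $\D_1=x^aQ$, where $Q\in A$ is monic in $\tau$. In case (ii), $a=0$ and $Q$ is distinguished. In both cases $B$ is $\D_1$-adically complete, and Weierstrass division gives $A/(\D_1^N)=B/(\D_1^N)$.

The ring $B$ is a completion of the excellent ring $A$. By Popescu's theorem \cite{Po}, it is a filtered colimit of smooth $A$-algebras. So $F$ comes from forms $F_S$ over a smooth $A$-algebra $S$ equipped with a homomorphism $S\to B$. By (RC2) and the usual limit arguments, we may choose $S$ so that $F_S$ defines a smooth family of rationally connected varieties over $S[1/\D_1]$.

Since $S$ is smooth, the homomorphism $S\to B/(\D_1^N)=A/(\D_1^N)$ lifts to $S\to A'$, for some \'etale $A$-algebra $A'$ with $A'/(\D_1^N)=A/(\D_1^N)$ \cite[Tag 07M7]{St}. By completeness there is an $A$-homomorphism $A'\to B$ lifting $A'\to B/(\D_1^N)$. Let $F'$ be the image of $F_S$ under $S\to A'\to B$. Then $F'\equiv F\bmod\D^N$.

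The image of $A'$ in $\Frac B$ generates a finite extension $L'$ of $\K((x))(\tau)$, and $F'$ defines a rationally connected variety over $L'$. The field $\bigcup_q\K((x^{1/q}))$ is algebraically closed. Its compositum with $L'$, taken inside $\bigcup_q\Frac B[x^{1/q}]$, is the function field of a curve over it. The lemma now follows from (RC3).
\end{proof}

\begin{prop}\label{disc}
There is $p\in K_\infty^{n+1}$ that is an $N$-approximate zero at every $v\in\VV$ with $\rho(v)\ge1$. There is also $p'\in K_\infty^{n+1}$ that is an $N$-approximate zero at every $v\in\VV$ with $\rho(v)\le2$.
\end{prop}

\begin{proof}
Take $F'$ and its zero $b$ from Lemma \ref{algebraic}, in case (i). The ring $B[x^{1/q}][1/x]$ is a Tate algebra in one variable, hence a principal ideal domain. So we may assume that the coordinates of $b$ generate an ideal of $B[x^{1/q}]$ containing some $x^r$. By Weierstrass division there is a vector $p$ with coordinates in $\K[[x^{1/q}]][\tau]\subset K_\infty$ such that $p\equiv b\bmod x^r\D^N$.

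If $\rho(v)\ge1$, then $v(\tau)\ge0$ and $v(x)>0$. So $B[x^{1/q}]$ maps to the completion of the valuation ring of $v$, compatibly with the inclusions of $R$ and of $\K[[x^{1/q}]][\tau]$. There we have
\[
v(F(b))=v((F-F')(b))\ge e\,v(b)+Nv(\D),
\]
\[
v(p-b)\ge r\,v(x)+Nv(\D)\ge v(b)+Nv(\D).
\]
As in \eqref{close}, it follows that $p$ is an $N$-approximate zero at $v$. To obtain $p'$, apply this result with $(y^{1/2},x)$ in place of $(x,y)$.
\end{proof}

To pass from $p$ to $p'$ we need a function that is very small on one side of a slope and very large on the other.

\begin{lemma}\label{switch}
Let $0<\rho_1<\rho_2$ and $0\ne f\in R_q$. There is $h\in K_q^*$ such that, for $v\in\VV$,
\[
v(h)\ge v(f)\ \text{ if }\rho(v)\ge\rho_2,\qquad v(h)\le-v(f)\ \text{ if }\rho(v)\le\rho_1 .
\]
\end{lemma}

\begin{proof}
We may assume $q=1$. An irreducible series $\varphi\in R$ not associated with $x$ or $y$ has a Newton polygon with a single compact edge, say from $(i,0)$ to $(0,j)$. Put $\rho(\varphi)=i/j$. If $\rho(v)\ne\rho(\varphi)$, then $v(\varphi)=\min(i\,v(x),j\,v(y))$. Put also $\rho(x)=0$ and $\rho(y)=\infty$.

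Choose positive integers $a,b$ with $\rho_1<b/a<\rho_2$. Write $f=f_+f_-$, where $f_+$ is the product of the irreducible factors with $\rho(\varphi)\ge b/a$. There is a constant $k$ such that $v(f_-)\le k\,v(x)$ when $\rho(v)\ge\rho_2$, and $v(f_+)\le k\,v(y)$ when $\rho(v)\le\rho_1$. Let
\[
h=\frac{f_+}{f_-}\Bigl(\frac{y^a}{x^b}\Bigr)^m .
\]
In these two ranges of slopes we have, respectively,
\[
v(h)-v(f)\ge\bigl(m(a\rho_2-b)-2k\bigr)v(x),
\]
\[
-v(h)-v(f)\ge\bigl(m(b/\rho_1-a)-2k\bigr)v(y).
\]
It suffices to take $m$ large.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Put $N_1=N+e(2c+1)+1$, and let $p,p'$ be given by Proposition \ref{disc} for $N_1$.

Let $v_0\in\VV$ be the monomial valuation with $v_0(x)=1$ and $v_0(y)=\sqrt2$, and let $\Omega$ be the completion of $K_\infty$ at $v_0$. The field $\Omega$ is Henselian, its residue field is $\K$, and its value group $\Q+\Q\sqrt2$ is divisible. As $\K$ is algebraically closed of characteristic zero, $\Omega$ is algebraically closed.

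Rescale $p$ and $p'$ so that $v_0(p)=v_0(p')=0$. Both are $N_1$-approximate zeros at $v_0$. By (H), the forms $F$ have unimodular zeros $b\equiv p$ and $b'\equiv p'$ modulo $\D^{N_1-c}\OO_\Omega$. Let $\g,g,g'$ be given by Proposition \ref{join} for $b$ and $b'$. Choose vectors of forms $\tilde\g,\tilde g,\tilde g'$ with coefficients in $K_\infty$, congruent to $\g,g,g'$ modulo $\D^{N_1-c}\OO_\Omega$, and such that
\[
\tilde\g_0=p,\qquad\tilde\g_d=p' .
\]
Then $F(\tilde\g)\equiv0\bmod\D^{N_1-ec}$, while $\tilde g\cdot\tilde\g\equiv\lambda^l$ and $\tilde g'\cdot\tilde\g\equiv\mu^l$ modulo $\D^{N_1-2c}$. So $v_0$ is positive on all the coefficients of
\begin{equation}\label{list}
\D^{c+1}\tilde g,\quad\D^{c+1}\tilde g',\quad\tilde g\cdot\tilde\g-\lambda^l,\quad\tilde g'\cdot\tilde\g-\mu^l,\quad\D^{-N-e(c+1)}F(\tilde\g).
\end{equation}

A nonzero element of $R_q$ has a unique monomial of least $v_0$-value, because $\sqrt2$ is irrational. For every $v\in\VV$ of slope close enough to $\sqrt2$, the same monomial is the unique one of least $v$-value, and so it computes $v$ on this element. Hence there are $1<\rho_1<\sqrt2<\rho_2<2$ such that the finitely many coefficients in \eqref{list} have positive value at every $v\in\VV$ with $\rho_1\le\rho(v)\le\rho_2$.

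Let $v$ be such a valuation, and let $\lambda,\mu\in K_\infty$ satisfy $\min(v(\lambda),v(\mu))=0$. Evaluated at $(\lambda,\mu)$, one of $\tilde g\cdot\tilde\g$ and $\tilde g'\cdot\tilde\g$ has value zero. Therefore
\[
v(\tilde\g(\lambda,\mu))\le(c+1)v(\D),\qquad v\bigl(F(\tilde\g(\lambda,\mu))\bigr)\ge\bigl(N+e(c+1)\bigr)v(\D).
\]
By homogeneity it follows that, for \emph{every} $h\in K_\infty$, the vector
\[
u=\tilde\g(h,1)=p+\tilde\g_1h+\dots+\tilde\g_{d-1}h^{d-1}+p'h^d
\]
is an $N$-approximate zero at all $v$ with $\rho_1\le\rho(v)\le\rho_2$.

It remains to choose $h$. Take $q$ and a nonzero $f_0\in R_q$ such that all the $f_0\tilde\g_j$ lie in $R_q^{n+1}$. Let $f$ be the product of $\D^N$, a nonzero coordinate of $f_0p$, and a nonzero coordinate of $f_0p'$. Let $h$ be given by Lemma \ref{switch}. If $\rho(v)\ge\rho_2$, then $v(h)\ge0$ and
\[
v(f_0u-f_0p)\ge v(h)\ge v(f)\ge v(f_0p)+Nv(\D).
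\]
Since $p$ is an $N$-approximate zero at $v$, so is $u$, by \eqref{close}. If $\rho(v)\le\rho_1$, the same argument applies to $h^{-d}u$ and $p'$.

Thus $u$ is an $N$-approximate zero at every $v\in\VV$. Taking $N=5c+2$ and applying Theorem \ref{correct}, we get $X(K_\infty)\ne\emptyset$.
\end{proof}

\section{Applications}\label{applications}

\subsection{The $C_1$ property}\label{secC1}
We use the following theorem of Hogadi and Xu \cite{HX}. Consider a dominant proper morphism from an irreducible variety to a smooth curve, over a field $L$ of characteristic zero, with rationally connected generic fibre. Then the fibre over any $L$-point contains a geometrically integral closed $L$-subvariety whose desingularizations are rationally connected.

\begin{lemma}\label{RCtoC1}
Let $L$ be a field of characteristic zero over which every rationally connected variety has a rational point. Then $L$ is $C_1$.
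\end{lemma}

\begin{proof}
Let $G$ be a nonzero form of degree $d\le n$ in $n+1$ variables. We may assume $d\ge2$. Consider the pencil $G+t\sum U_i^d=0$. Its generic member is a smooth Fano hypersurface, so it is rationally connected \cite[V.2.13]{Ko}. Apply the theorem of Hogadi and Xu to the component of the total space that dominates the $t$-line. It gives a morphism from a rationally connected variety over $L$ to $\{G=0\}$. So $G$ has a nontrivial zero.
\end{proof}

Theorem \ref{C1} follows from Theorem \ref{main} and this lemma.

\subsection{Henselian rings and abelian extensions}

\begin{proof}[Proof of Theorem \ref{artin}]
The Henselian ring $A$ contains all the roots of unity. So the maximal abelian extension of $\Frac A$ does contain the roots of $x$ and $y$. By Lemma \ref{RCtoC1}, it suffices to find a point on a rationally connected variety $X$ over $L$.

The integral closure of $A$ in a finite extension of $\Frac A$ satisfies the same hypotheses as $A$. So we may assume that $A$ is normal and that $X$ is defined over $\Frac A$. The completion $\wh A$ is then a normal domain. After choosing a coefficient field $\K$, it is finite over $R=\K[[x,y]]$.

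The Weil restriction of $X$ from $\Frac\wh A$ to $K$ is geometrically a product of rationally connected varieties, so it is rationally connected. By Theorem \ref{main} it has a point over some $K_q$. Hence $X$ has a point over the field $(\Frac\wh A)(x^{1/q},y^{1/q})$.

Let $A'\subset L$ be the integral closure of $A$ in $(\Frac A)(x^{1/q},y^{1/q})$. Its completion $\wh{A'}$ is a domain that contains $\wh A$ and the $q$-th roots of $x$ and $y$. So the homogeneous equations of $X$ have a nonzero solution in $\wh{A'}$. The ring $A'$ is excellent and Henselian, so solutions in $\wh{A'}$ of polynomial equations over $A'$ can be approximated by solutions in $A'$ \cite{Po}. This gives a point of $X(L)$.
\end{proof}

In particular Theorems \ref{main} and \ref{C1} also hold for convergent complex Puiseux series and for algebraic Puiseux series.

\subsection{Cyclic extensions}\label{cyclic}
If the coordinates may depend on the variety, a root of one of them is enough.

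\begin{prop}
Let $X$ be a rationally connected variety over $K$. For a general linear form $\ell$ in $x$ and $y$, there is $q\ge1$ such that $X$ has a point over $K(\ell^{1/q})$.
\end{prop}

\begin{proof}
We may assume $\dim X>0$. Choose $F$ and $\D$ as in Section \ref{prelim}, and let $\ell$ be a linear form that does not divide $\D$. After a linear change of coordinates, $\ell=x$. Lemma \ref{algebraic} in case (ii), with $N=5c+2$, gives forms $F'\equiv F\bmod\D^N$ having a nontrivial zero $u$ in $R[x^{1/q}]^{n+1}$. Since $F(u)=(F-F')(u)$, the vector $u$ is an $N$-approximate zero at every $v\in\VV$. We conclude by Theorem \ref{correct}, applied to $L=K(x^{1/q})$.
\end{proof}

\end{document}
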